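\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Ergodic optimization on Anosov manifolds]{Ergodic optimization for functions on Anosov manifolds: the least damped geodesic is generically closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian manifold of any dimension whose geodesic flow is Anosov. We prove that for an open and dense set of functions in $C^{0,\alpha}(M)$, $\alpha\in(0,1]$, or in $C^1(M)$, the minimal average along geodesics is attained on a single unoriented closed geodesic and by no other invariant measure. This settles the H\"older and $C^1$ cases of the typical periodic optimization problem for observables that depend on position only. It also settles the H\"older case for observables invariant under time reversal. In particular, Lebeau's constant of a $C^1$-generic smooth damping is the mean of the damping over one closed geodesic.
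\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Context and motivation.}
Let $M$ be a closed Riemannian manifold with unit tangent bundle $SM$, and let $\gamma_v$ be the geodesic with initial velocity $v$. The minimal geodesic average of a continuous function $u:M\to\R$ is
\[
\beta(u)=\lim_{T\to\infty}\ \min_{v\in SM}\frac1T\int_0^Tu(\gamma_v(t))\,dt .
\]
When $u\ge0$ is the damping in the equation $\partial_t^2y-\Delta y+2u\,\partial_ty=0$, this number is the geometric term in Lebeau's formula for the optimal decay rate of the energy \cite{Le}. In negative curvature, the known bounds for the high-frequency spectrum depend on the size of the set of geodesics that realize $\beta(u)$ \cite{An,No,Sc2}. So one would like to know what this set is for a typical $u$.

Yuan and Hunt \cite{YH} conjectured that a typical observable of a hyperbolic system is optimized by a periodic orbit. For H\"older observables, Contreras \cite{Co} proved this for expanding maps. Huang, Lian, Ma, Xu and Zhang proved it for hyperbolic maps and flows, and added the $C^1$ case \cite{HLMXZ1,HLMXZ2}; see also \cite{MSV}. Later work treats smooth observables of analytic expanding circle maps \cite{GSZ}, prevalence \cite{HKL} and countable Markov shifts \cite{HJXXZ}. The Lagrangian counterpart, Ma\~n\'e's conjecture, has been proved in the $C^2$ topology by Du, Su and Thieullen \cite{DST}.

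These results do not answer the question for functions on $M$. Applied to an Anosov geodesic flow, the theorem of \cite{HLMXZ2} gives an open and dense set of functions on $SM$ whose minimizing measure is unique and periodic. That set contains no function on $M$ at all, because such a function has the same average along a geodesic and along its reverse. In Ma\~n\'e's problem the perturbations do depend on position only, but there the minimizing set projects injectively to $M$, by Mather's graph theorem. The geodesics that realize $\beta(u)$ have no graph property. To our knowledge the question has remained open, even on hyperbolic surfaces.

\medskip
\noindent{\bf Summary of the results.}
The following statement is a special case of Theorem \ref{T:main}.

\medskip
\noindent{\bf Theorem A.}
{\it Let $M$ be a closed Riemannian manifold with Anosov geodesic flow. For every $u$ in an open and dense subset of $C^{0,\alpha}(M)$, $\alpha\in(0,1]$, or of $C^1(M)$, there is a closed geodesic $\gamma$ such that the invariant measures realizing $\beta(u)$ are exactly those carried by the two orientations of $\gamma$. The geodesic $\gamma$ is a locally constant function of $u$.}

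\medskip
\noindent{\bf Remarks on techniques of the proof.}
In \cite{Co,HLMXZ1,HLMXZ2} one finds a periodic orbit whose cost is small compared with the distance between its strands, and one then penalizes the distance to this orbit in phase space. With penalties defined on $M$, two further difficulties appear.

(1) A long closed geodesic is dense in $M$ at a much finer scale than in $SM$, so the distance to it in $M$ can be a very weak penalty. We construct an orbit with a power bound on the number of strands in every ball. For such an orbit the penalty on $M$ dominates the penalty on $SM$, with a constant independent of the period.

(2) A closed geodesic can run extremely close to its own reverse. Cutting at such a place does not produce a shorter orbit, so these encounters cannot be removed, and a competitor can change orientation there almost without penalty. We show that all the encounters are nested around two points of the orbit, which we call poles. We also choose the orbit so that it satisfies an \emph{exact} optimality inequality. A small reward placed at one pole then makes it minimizing.

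We use two results of \cite{HLMXZ2}: a Ma\~n\'e lemma for flows without loss of regularity, based on work of Bousch \cite{Bo}, and the flow version of the approximation theorem of Bressaud and Quas \cite{BQ}. Selecting an orbit by a supporting line, and spreading a closing error over a long time window, are devices that also appear in \cite{DST}. Lemma \ref{L:lock} is a variant of the locking property of \cite{YH,BZ}.

\medskip
\noindent{\bf Structure of this paper.}
Section \ref{S:setting} contains the setting and the main theorem. Section \ref{S:tools} collects the properties of the geodesic flow that we need. The main theorem is proved in Section \ref{S:proof}, apart from three technical lemmas whose proofs are in Section \ref{S:tech}. Section \ref{S:further} gives a consequence for damped waves and states what is left open.

\section{Main setting and results}\label{S:setting}

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension at least two whose geodesic flow $\phi_t:SM\to SM$ is Anosov. Every metric of negative curvature has this property. Let $\pi:SM\to M$ be the projection and let $\iota v=-v$, so that $\iota\phi_t=\phi_{-t}\iota$. A function $f$ on $SM$ is \emph{even} if $f\circ\iota=f$. We identify a function $u$ on $M$ with the even function $u\circ\pi$.

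We write $d_M$ for the distance on $M$ and $d$ for the Sasaki distance on $SM$. The norm of $C^{0,\alpha}$ is $\|f\|_\alpha=\|f\|_0+[f]_\alpha$, where $\|f\|_0$ is the supremum norm and $[f]_\alpha$ is the H\"older constant. We fix $\alpha\in(0,1]$ and put $\theta=\alpha/2$.

Let $\cM$ be the set of invariant Borel probability measures of the flow. For continuous $f$ let
\[
\beta(f)=\min_{\mu\in\cM}\int f\,d\mu .
\]
For functions on $M$ this agrees with the definition in the introduction. A measure attaining the minimum is called \emph{minimizing} for $f$.

For a closed orbit $\cO$, let $\mu_\cO$ be its invariant probability measure and let $\Gamma_\cO=\cO\cup\iota\cO$. The orbits $\cO$ and $\iota\cO$ are distinct, since $\phi_{2t}v=\iota v$ would give $\phi_tv=\iota\phi_tv$.

\begin{defn}
An even continuous function $f$ is \emph{locked} on $\cO$ if there is $r>0$ with the following property. For every even $h$ with $\|h\|_\theta<r$, the minimizing measures of $f+h$ are exactly the convex combinations of $\mu_\cO$ and $\mu_{\iota\cO}$.
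\end{defn}

\begin{thm}\label{T:main}
Let $F\in C^{0,\alpha}(SM)$ be even.
\begin{itemize}
\item[I)] The set of $u\in C^{0,\alpha}(M)$ such that $F+u$ is locked on a closed orbit is open and dense in $C^{0,\alpha}(M)$.
\item[II)] If $\alpha=1$, the set of $u\in C^1(M)$ such that $F+u$ is locked on a closed orbit is open and dense in $C^1(M)$.
\end{itemize}
In both cases, every $u$ can be moved into the set by adding a $C^\infty$ function of arbitrarily small norm.
\end{thm}

Theorem A is the case $F=0$. Applying Part I) near $u=0$ for each $F$ shows that the locked functions are also open and dense among the even functions in $C^{0,\alpha}(SM)$. Changing signs gives the same statements for maximal averages.

\section{Properties of Anosov geodesic flows}\label{S:tools}

\subsection{Conventions}
Multiplying the metric by a constant does not affect Theorem \ref{T:main}. So, until the end of Section \ref{S:tech}, we assume that the injectivity radius is greater than $100$. The map $\iota$ is an isometry and $\pi$ is $1$-Lipschitz. There are constants $\Lambda,c_0>0$ such that
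\begin{equation}\label{E:basic}
\begin{gathered}
d(\phi_tv,\phi_tv')\le e^{\Lambda|t|}d(v,v'),\qquad d(v,\iota v)\ge c_0,\\
d(\phi_tv,v)\ge|t|\quad\text{for }|t|\le100 .
\end{gathered}
\end{equation}

A \emph{segment} $\sigma$ is a curve $t\mapsto\phi_tv$, $0\le t\le\ell$. Its length is $|\sigma|=\ell$, its endpoints are $\sigma^-=v$ and $\sigma^+=\phi_\ell v$, and
\[
\la\sigma,f\ra=\int_0^\ell f(\phi_tv)\,dt .
\]
Its \emph{reverse} is the segment of the same length from $\iota\sigma^+$ to $\iota\sigma^-$. A closed orbit is a segment of positive length with $\sigma^-=\sigma^+$, taken up to the choice of starting point. It need not be primitive. Only finitely many closed orbits have length below a given bound.

\subsection{Closing chains of segments}
A \emph{chain} is a cyclic sequence of segments $\sigma_1,\dots,\sigma_n$. Its \emph{length} is $\sum_i|\sigma_i|$ and its \emph{defect} is $\sum_id(\sigma_i^+,\sigma_{i+1}^-)$, where $\sigma_{n+1}=\sigma_1$.

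\begin{lem}\label{L:chain}
There are $C_0\ge1$ and $\delta_0>0$, with $C_0\delta_0\le1/20$, such that the following holds. For every chain of at most four segments, of length $\ell\ge1$ and defect $\delta\le\delta_0$, there is a closed orbit $\cQ$ with
\[
\big||\cQ|-\ell\big|\le C_0\delta,\qquad
\Big|\la\cQ,f\ra-\sum_i\la\sigma_i,f\ra\Big|\le C_0\|f\|_\alpha\delta^\alpha
\quad\text{for all }f\in C^{0,\alpha}(SM).
\]
\end{lem}

\subsection{The Ma\~n\'e lemma and periodic approximation}
We quote Lemmas 3.7 and 3.11 of \cite{HLMXZ2}, applied to the Anosov flow $\phi_t$.
\begin{itemize}
\item[(M)] For $f\in C^{0,\alpha}(SM)$ there are $t_0>0$ and $V\in C^{0,\alpha}(SM)$ such that
\[
\bar f:=\frac1{t_0}\int_0^{t_0}f\circ\phi_t\,dt-\beta(f)-V\circ\phi_{t_0}+V\ \ge\ 0 .
\]
\item[(A)] For every nonempty compact invariant set $Z\subset SM$ and every $k\ge0$,
\[
\lim_{S\to\infty}S^k\min_{|\cQ|\le S}\la\cQ,d(\cdot,Z)^\alpha\ra=0,
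\]
where the minimum is over closed orbits.
\end{itemize}

\begin{lem}\label{L:reveal}
For every even $f\in C^{0,\alpha}(SM)$ there is an even function $w\ge0$ in $C^{0,\alpha}(SM)$ such that $\int w\,d\mu=\int f\,d\mu-\beta(f)$ for all $\mu\in\cM$, and
\begin{equation}\label{E:BQ}
\inf_{\cQ\text{ closed}}|\cQ|^k\la\cQ,w\ra=0\qquad\text{for every }k\ge0 .
\end{equation}
\end{lem}

\begin{proof}
Take $w=(\bar f+\bar f\circ\iota)/2$. The identity for the integrals holds because $f$ is even and $\iota_*$ preserves $\cM$. The function $w$ vanishes on the support $Z$ of a minimizing measure. Hence $w\le[w]_\alpha d(\cdot,Z)^\alpha$, and (A) gives \eqref{E:BQ}.
\end{proof}

\subsection{Distances in the base and in phase space}
We parametrize a primitive closed orbit $\cO$ of length $L$ as $z_s=\phi_sz_0$, $s\in\R/L\Z$, and we write $z_{[s,t]}$ for its arcs.

\begin{defn}
Let $0<G\le1$. The orbit $\cO$ is \emph{$G$-sparse} if the following holds. Whenever $s_1,\dots,s_N$, $N\ge2$, are at mutual distance at least $1$ in $\R/L\Z$, and the points $z_{s_i}$ lie in a closed ball of radius $r$, one has $r\ge GN^2$.
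\end{defn}

Taking $N=2$ and using \eqref{E:basic}, we see that a $G$-sparse orbit satisfies
\begin{equation}\label{E:gap}
d(z_s,z_t)<4G\ \Longrightarrow\ \operatorname{dist}_{\R/L\Z}(s,t)<1\ \text{ and }\ \operatorname{dist}_{\R/L\Z}(s,t)\le d(z_s,z_t).
\end{equation}
For $Y\subset SM$ put $\widehat Y=\{\phi_tx:\ x\in Y\cup\iota Y,\ |t|\le1\}$. Note that $\widehat\cO=\Gamma_\cO$.

\begin{lem}\label{L:proj}
There is $c_1\in(0,1)$, depending only on $M$, with the following property. Let $\cO$ be $G$-sparse, and let $Y$ be either $\cO$ or a closed arc of $\cO$ of length at least $1$. Then for every $v\in SM$,
\[
\int_0^1\min\{d_M(\pi\phi_tv,\pi Y),G\}^\alpha\,dt\ \ge\ c_1\min\{d(v,\widehat Y),G\}^\alpha .
\]
\end{lem}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Subsection \ref{SS:lock} reduces the theorem to making one closed orbit minimizing. The orbit is constructed in Subsection \ref{SS:good} and the perturbation in Subsection \ref{SS:main}. Subsection \ref{SS:end} concludes the proof.

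\subsection{Locking property of closed geodesics}\label{SS:lock}

\begin{lem}\label{L:lock}
Let $f$ be even and continuous, and suppose that $\mu_\cO$ is minimizing for $f$. Let $p\in C(M)$ vanish on $\pi\cO$ and be positive elsewhere. Then $f+p$ is locked on $\cO$.
\end{lem}

\begin{proof}
Write $L=|\cO|$ and $\varrho=d(\cdot,\Gamma_\cO)$. We first show that there is $K>0$ with
\begin{equation}\label{E:lock}
\int\varrho^\theta\,d\mu\le K\int p\,d\mu\qquad\text{for all }\mu\in\cM .
\end{equation}
The closed orbits $\cO$ and $\iota\cO$ are hyperbolic. So there are $r_0,\lambda>0$ and $C\ge\operatorname{diam}SM$ such that $\varrho(v)\le Ce^{-\lambda n}$ whenever $\varrho(\phi_tv)\le r_0$ for all $|t|\le n$.

The continuous function $q=\int_0^1p\circ\phi_t\,dt$ is positive outside $\Gamma_\cO$, because a geodesic arc contained in $\pi\cO$ is an arc of that closed geodesic. Hence $q\ge q_0>0$ on $\{\varrho\ge e^{-\Lambda}r_0\}$. If $\varrho(v)>Ce^{-\lambda n}$ for an integer $n\ge1$, then $\varrho(\phi_jv)\ge e^{-\Lambda}r_0$ for some integer $j$ with $|j|\le n$. Therefore
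\[
\mu\{\varrho>Ce^{-\lambda n}\}\le\frac{2n+1}{q_0}\int p\,d\mu .
\]
Multiplying by $(Ce^{-\lambda(n-1)})^\theta$ and summing over $n\ge1$ gives \eqref{E:lock}.

Now let $h\in C^{0,\theta}(SM)$ be even. The function $\frac1L\int_0^Lh\circ\phi_t\,dt$ equals $\int h\,d\mu_\cO$ on all of $\Gamma_\cO$, and its $\theta$-H\"older constant is at most $e^{\Lambda L}[h]_\theta$. Together with \eqref{E:lock}, this gives
\[
\int(f+p+h)\,d\mu-\int(f+p+h)\,d\mu_\cO\ \ge\ \big(K^{-1}-e^{\Lambda L}[h]_\theta\big)\int\varrho^\theta\,d\mu .
\]
If $[h]_\theta$ is small, the right side is positive unless $\mu(\Gamma_\cO)=1$. If $\mu(\Gamma_\cO)=1$, the left side vanishes by evenness.
\end{proof}

\subsection{Good closed geodesics}\label{SS:good}
Given a parametrized closed orbit and $G>0$, call $(a,b)\in\R^2$ an \emph{antiparallel pair} if $d(z_a,\iota z_b)\le G$. This relation is closed, symmetric and $L$-periodic in each variable.

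\begin{prop}\label{P:good}
Let $w\ge0$ be an even function in $C^{0,\alpha}(SM)$ that satisfies \eqref{E:BQ}, and suppose that $\la\cQ,w\ra>0$ for every closed orbit $\cQ$. There is $k_0$ such that for all $k\ge k_0$ and $H\ge10$ one can find a primitive closed orbit $\cO$ of length $L\ge H$ and numbers $\kappa\in(0,1]$, $G\in(0,\delta_0]$ with the following properties.
\begin{itemize}
\item[(G1)] The number $R=\la\cO,w+\kappa\ra$ satisfies $R\le2G^\alpha/k$, and $\la\cQ,w+\kappa\ra\ge R$ for every closed orbit $\cQ$.
\item[(G2)] $\cO$ is $G$-sparse.
\item[(G3)] There are an origin $z_0$ and a number $m\in(0,L)$ such that every antiparallel pair has, modulo $L$, one entry in $[H,m-H]$ and the other in $[m+H,L-H]$.
\end{itemize}
\end{prop}

The points $z_0$ and $z_m$ are the poles mentioned in the introduction.

\begin{proof}
Let $W=C_0(\|w\|_\alpha+1)$. Choose $k_0\ge4$ so that $1.05^{k-4}\ge3+4Wk^2$ for all $k\ge k_0$.

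\medskip
\noindent{\bf Step 1. Choice of the orbit.}
Take a closed orbit $\cQ_0$ and put $L_*=2|\cQ_0|$. Let
\[
c=\min_{|\cQ|<L_*}\frac{\la\cQ,w\ra}{|\cQ|^{-k}-L_*^{-k}},
\]
and let $\cO$ be a closed orbit attaining the minimum. We have $0<c\le2|\cQ_0|^k\la\cQ_0,w\ra$. By \eqref{E:BQ} we can therefore make $c$ as small as we like, for fixed $k$ and $H$. Put
\[
L=|\cO|,\qquad E=cL^{-k},\qquad\kappa=kE/L,\qquad G=(k^2E)^{1/\alpha}.
\]
Then $\la\cO,w\ra\le E\le c$. Only finitely many closed orbits are shorter than $H$, and each has a positive $w$-integral. So for small $c$ we have
\begin{equation}\label{E:small}
L\ge H,\qquad\kappa\le1,\qquad4GL^2\le\delta_0,\qquad Ge^{\Lambda(2H+2)}<c_0 .
\end{equation}
Here we used $G\le G^\alpha\le k^2cL^{-2}$.

The inequality $\la\cQ,w\ra\ge c(|\cQ|^{-k}-L_*^{-k})$ holds for all closed orbits, trivially so when $|\cQ|\ge L_*$. It is an equality for $\cO$. Hence, by the convexity of $x\mapsto x^{-k}$,
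\begin{equation}\label{E:select}
\la\cQ,w\ra-\la\cO,w\ra\ \ge\ E\big((L/|\cQ|)^k-1\big)\ \ge\ -\kappa(|\cQ|-L).
\end{equation}
Since $R\le(k+1)E\le2G^\alpha/k$, this proves (G1). As $R>0$, property (G1) forces $\cO$ to be primitive.

\medskip
\noindent{\bf Step 2. There are no shortcuts.}
Consider a chain made of one or two arcs of $\Gamma_\cO$, of length $\ell\in[1,0.9L]$ and defect $\delta$. We claim that
\begin{equation}\label{E:short}
\delta\ge4G(L/\ell)^2 .
\end{equation}
By \eqref{E:small} we may assume $\delta\le\delta_0$. Since $w$ is even, each arc has $w$-integral at most $E$. Lemma \ref{L:chain} gives a closed orbit $\cQ$ with $|\cQ|\le1.05\,\ell$ and $\la\cQ,w\ra\le2E+W\delta^\alpha$. Put $x=L/\ell$, so that $x/1.05\ge1.05$. By \eqref{E:select},
\[
W\delta^\alpha\ge E\big((x/1.05)^k-3\big)\ge E\big(1.05^{k-4}x^2-3\big)\ge4Wx^2G^\alpha .
\]
This proves \eqref{E:short}.

Suppose that $N\ge2$ points of $\cO$, at mutual time distance at least $1$, lie in a closed ball of radius $r$. Two of them bound an arc whose length is in $[1,L/N]$. Applying \eqref{E:short} to this arc gives $2r\ge4GN^2$, which proves (G2).

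\medskip
\noindent{\bf Step 3. The poles.}
Let $(a,b)$ and $(a',b')$ be antiparallel pairs with $a\le a'$ and $b\le b'$. The arc $z_{[a,a']}$ and the reverse of $z_{[b,b']}$ form a chain of defect at most $2G$. By \eqref{E:short},
\begin{equation}\label{E:star}
(a'+b')-(a+b)\notin[1,0.9L].
\end{equation}

If there is no antiparallel pair, (G3) is vacuous. Otherwise take a pair for which $|b-a|$ is smallest, and choose the origin so that this pair is $(-h,h)$ with $h\ge0$. Applying $\phi_h$ gives $c_0\le d(z_0,\iota z_0)\le e^{\Lambda h}G$. So $h\ge2H+2$ by \eqref{E:small}.

Call an antiparallel pair \emph{reduced} if $0\le a\le b\le L$. Up to periods and the order of the entries, every pair is reduced. By the choice of $h$, a reduced pair satisfies
\[
b-a\ge2h,\qquad a+L-b\ge2h .
\]
Apply \eqref{E:star} to $(-h,h),(a,b)$ and then to $(a,b),(L-h,L+h)$. In both cases the difference of the sums is at least $2h$, so
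\begin{equation}\label{E:sum}
0.9L<a+b<1.1L .
\end{equation}

Next we show that
\begin{equation}\label{E:pole0}
h-1\le a\le b\le L-h+1 .
\end{equation}
If $a<h-1$, then $b-L\le a-2h<-h$. The pairs $(b-L,a)$ and $(-h,h)$ then violate \eqref{E:star}, because $1<L-a-b<0.1L$. In the same way, if $b>L-h+1$, the pairs $(L-h,L+h)$ and $(b,a+L)$ violate \eqref{E:star}.

Finally, any two reduced pairs $(a,b)$, $(a',b')$ satisfy $b\ge a'+h$. Otherwise $a\le b-2h<a'-h$ and $b<a'+h\le b'-h$. By \eqref{E:sum}, the difference of the sums would then lie in $(2h,0.2L)$, contradicting \eqref{E:star}.

Let $a^*$ be the largest first entry of a reduced pair, and put $m=a^*+h/2$. Every reduced pair then has $a\le m-h/2$ and $b\ge m+h/2$. Together with \eqref{E:pole0}, this gives (G3).
\end{proof}

\subsection{Main proposition}\label{SS:main}

\begin{prop}\label{P:main}
Let $f\in C^{0,\alpha}(SM)$ be even and let $\eps\in(0,1)$. There are a closed orbit $\cO$ and a function $u_0\in C^{0,\alpha}(M)$, with $\|u_0\|_\alpha\le4\eps/c_1$, such that $\mu_\cO$ is minimizing for $f+u_0$.
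\end{prop}

\begin{proof}
Let $w$ be given by Lemma \ref{L:reveal}. If $\la\cQ,w\ra=0$ for some closed orbit $\cQ$, take $\cO=\cQ$ and $u_0=0$. Otherwise Proposition \ref{P:good} applies. Put
\[
W=C_0(\|w\|_\alpha+1),\qquad T=2(W+1)/\eps,\qquad B=e^{3\Lambda T},\qquad H=3T+10,
\]
and choose $k\ge k_0$ so large that
\begin{equation}\label{E:k}
\frac2{c_1k}\le\min\Big\{\eps,\frac1{4TB}\Big\},\qquad k\ge16B\Big(\frac{3T}{c_1}+2\Big).
\end{equation}
Let $\cO,L,\kappa,G,R,z_0,m$ be as in Proposition \ref{P:good}, and write $\Gamma=\Gamma_\cO$. Define two functions on $M$ and one on $SM$:
\begin{gather*}
P=\min\{d_M(\cdot,\pi\cO),G\}^\alpha,\qquad
\psi=\min\{d_M(\cdot,\pi z_{[3,L-3]}),G\}^\alpha,\\
\rho=\min\{d(\cdot,\Gamma),G\}.
\end{gather*}
We have $\|P\|_\alpha,\|\psi\|_\alpha\le2$ and $[\psi]_\alpha\le1$. Lemma \ref{L:proj} with $Y=\cO$ gives
\begin{equation}\label{E:Prho}
\int P\,d\mu\ge c_1\int\rho^\alpha\,d\mu\qquad\text{for all }\mu\in\cM .
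\end{equation}
For $Y=z_{[3,L-3]}$, \eqref{E:gap} and (G3) give $d(z_0,\widehat Y)\ge G$. So the same lemma gives $\la\cO,\psi\ra\ge c_1G^\alpha$. Put
\[
\eta=\frac R{\la\cO,\psi\ra},\qquad w_1=w+\kappa-\eta\psi,\qquad u_0=\frac\eps{c_1}P-\eta\psi .
\]
The function $w_1$ is even, and by (G1) and \eqref{E:k},
\begin{equation}\label{E:eta}
\la\cO,w_1\ra=0,\qquad w_1\ge-\eta G^\alpha\ge-\frac R{c_1},\qquad\eta\le\min\Big\{\eps,\frac1{4TB}\Big\}.
\end{equation}
In particular $\|u_0\|_\alpha\le4\eps/c_1$. By \eqref{E:Prho}, every $\mu\in\cM$ satisfies
\[
\int(f+u_0)\,d\mu-\beta(f)+\kappa\ \ge\ \int(w_1+\eps\rho^\alpha)\,d\mu,
\]
and the left side vanishes for $\mu=\mu_\cO$. It is therefore enough to prove that
\begin{equation}\label{E:goal}
\int(w_1+\eps\rho^\alpha)\,d\mu\ge0\qquad\text{for every ergodic }\mu\in\cM .
\end{equation}

For each $v\in SM$ choose a nearest point $\nu(v)\in\Gamma$, in such a way that $\nu(\iota v)=\iota\nu(v)$. No regularity of $\nu$ is needed. Call a segment $\sigma$ a \emph{piece} if $T\le|\sigma|\le3T$, and put
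\[
e(\sigma)=\rho(\sigma^-)^\alpha+\rho(\sigma^+)^\alpha,\qquad
\cC(\sigma)=\la\sigma,w_1\ra+(W+1)\,e(\sigma).
\]
Both quantities are unchanged when $\sigma$ is reversed.

\medskip
\noindent{\bf Claim.} {\it There is a bounded function $\Psi:\Gamma\to\R$ such that every piece $\sigma$ satisfies}
\begin{equation}\label{E:claim}
\cC(\sigma)\ge\Psi(\nu(\sigma^+))-\Psi(\nu(\sigma^-)).
\end{equation}

We first deduce \eqref{E:goal} from the Claim. Let $v$ be a generic point of $\mu$. For $i\ge0$, let $t_i$ be a point of $[2iT,(2i+1)T]$ at which $\rho(\phi_tv)$ is smallest. The times $t_i$ cut the orbit of $v$ into pieces $\sigma_0,\sigma_1,\dots$, and
\[
(W+1)\sum_{i<n}e(\sigma_i)\le2(W+1)\sum_{i\le n}\rho(\phi_{t_i}v)^\alpha\le\eps\int_0^{(2n+1)T}\rho(\phi_tv)^\alpha\,dt .
\]
Summing \eqref{E:claim} over $i<n$, we get
\[
\int_{t_0}^{t_n}w_1(\phi_tv)\,dt+\eps\int_0^{(2n+1)T}\rho(\phi_tv)^\alpha\,dt\ \ge\ -2\sup|\Psi| .
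\]
Dividing by $2nT$ and letting $n\to\infty$ gives \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of the Claim]
Let $\Phi(s)=\int_0^sw_1(z_t)\,dt$. This function is $L$-periodic. The nonnegative functions $w+\kappa$ and $\eta\psi$ both have integral $R$ over $\cO$, so $|\Phi|\le R$. Put
\[
D=\Big(\frac{3T}{c_1}+2\Big)R,\qquad\delta_1=\frac G{4B}.
\]
By \eqref{E:eta}, (G1) and \eqref{E:k},
\begin{equation}\label{E:D}
\la\sigma,w_1\ra\ge2R-D\ \text{ for every piece }\sigma,\qquad
\delta_1^\alpha\ge\frac{G^\alpha}{4B}\ge\frac{kR}{8B}\ge2D .
\end{equation}

Call a piece \emph{close} if $\rho\le\delta_1$ at both of its endpoints, and \emph{far} otherwise. Let $\sigma$ be a close piece of length $\ell$, and put $x=\nu(\sigma^-)$, $y=\nu(\sigma^+)$. By \eqref{E:basic},
\begin{gather}
d(\phi_\ell x,y)\le B\rho(\sigma^-)+\rho(\sigma^+)\le\min\{G/2,\,Be(\sigma)\},\label{E:close1}\\
\la\sigma,\psi\ra\le\int_0^\ell\psi(\phi_tx)\,dt+3TB\,e(\sigma).\label{E:close2}
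\end{gather}
We say that $\sigma$ \emph{leads from $x$ to $y$}.

\medskip
\noindent{\bf Step 1. Close pieces that keep the orientation.}
Suppose that $\sigma$ leads from $z_s$ to a point of $\cO$. By \eqref{E:gap} and \eqref{E:close1}, this point is $z_t$ with $t=s+\ell+\tau$, where $|\tau|<1$ and $|\tau|\le Be(\sigma)$. Note that $s<t<s+L$. Apply Lemma \ref{L:chain} to the chain formed by $\sigma$ and $z_{[t,s+L]}$, and apply (G1) to the resulting closed orbit. This gives
\[
\la\sigma,w+\kappa\ra+We(\sigma)\ \ge\ R-\la z_{[t,s+L]},w+\kappa\ra=\la z_{[s,t]},w+\kappa\ra .
\]
Since $0\le\psi\le1$, \eqref{E:close2} gives $\la\sigma,\psi\ra\le\la z_{[s,t]},\psi\ra+4TB\,e(\sigma)$. As $4TB\eta\le1$, we obtain
\begin{equation}\label{E:keep}
\cC(\sigma)\ge\Phi(t)-\Phi(s).
\end{equation}
By reversal, \eqref{E:keep} also holds for a close piece leading from $\iota z_t$ to $\iota z_s$.

\medskip
\noindent{\bf Step 2. Close pieces that change the orientation.}
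For a close piece $\sigma$ leading from $z_s$ to $\iota z_t$, and a close piece $\sigma'$ leading from $\iota z_{t'}$ to $z_{s'}$, define
\[
X(\sigma)=\cC(\sigma)+\Phi(s)+\Phi(t),\qquad
X'(\sigma')=\cC(\sigma')-\Phi(s')-\Phi(t').
\]
Both numbers are at least $-D$, by \eqref{E:D}. We show that
\begin{equation}\label{E:XY}
X(\sigma)+X'(\sigma')\ge0 .
\end{equation}

Let $I_-=(3,m)$ and $I_+=(m,L-3)$. By \eqref{E:close1}, the pairs $(s+|\sigma|,t)$ and $(s',t'-|\sigma'|)$ are antiparallel. By (G3) and the choice of $H$, the interval $[s,s+|\sigma|]$ lies, modulo $L$, in one of $I_\pm$, and $t$ lies in the other. The same is true of the interval $[t'-|\sigma'|,t']$ and the point $s'$. Since $\psi(z_r)=0$ for $r\in I_\pm$, \eqref{E:close2} and \eqref{E:eta} give
\begin{equation}\label{E:nopsi}
\la\sigma,w+\kappa\ra\le\la\sigma,w_1\ra+e(\sigma),\qquad
\la\sigma',w+\kappa\ra\le\la\sigma',w_1\ra+e(\sigma').
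\end{equation}

Reversing $\sigma$ exchanges $s$ and $t$ and does not change $X(\sigma)$. Reversing $\sigma'$ exchanges $s'$ and $t'$ and does not change $X'(\sigma')$. So we may assume that
\[
t,\,s'\in I_-,\qquad s,\,t'\in I_+ .
\]
Consider the chain
\[
z_{[s',s]},\qquad\sigma,\qquad\text{the reverse of }z_{[t'-L,t]},\qquad\sigma' .
\]
Its defect is at most $4\delta_1\le\delta_0$. The function $\psi$ vanishes on the first arc. The arc $z_{[t'-L,t]}$ contains $z_{[-3,3]}$ exactly once, so $\eta\psi$ has integral $R$ along it. Thus
\[
\la z_{[s',s]},w+\kappa\ra=\Phi(s)-\Phi(s'),\qquad
\la z_{[t'-L,t]},w+\kappa\ra=\Phi(t)-\Phi(t')+R .
\]
Now Lemma \ref{L:chain}, (G1), \eqref{E:nopsi} and the evenness of $w$ give
\[
R\le\Phi(s)-\Phi(s')+\Phi(t)-\Phi(t')+R+\cC(\sigma)+\cC(\sigma'),
\]
which is \eqref{E:XY}.

\medskip
\noindent{\bf Step 3. The function $\Psi$.}
Let $\xi=\min\{D,\inf_\sigma X(\sigma)\}$, with $\inf\emptyset=+\infty$. Then $|\xi|\le D$ and $X\ge\xi$. By \eqref{E:XY} and the bound $X'\ge-D$, we also have $X'\ge-\xi$. Define
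\[
\Psi(z_s)=\Phi(s),\qquad\Psi(\iota z_s)=\xi-\Phi(s).
\]
For close pieces that keep the orientation, \eqref{E:claim} is \eqref{E:keep}. For close pieces that change it, \eqref{E:claim} is one of the inequalities $X\ge\xi$ and $X'\ge-\xi$. For a far piece, $e(\sigma)\ge\delta_1^\alpha$, so \eqref{E:D} gives
\[
\cC(\sigma)\ge2R+D\ge\sup\Psi-\inf\Psi .
\]
This proves the Claim.
\end{proof}

\subsection{Proof of Parts I) and II)}\label{SS:end}
By definition, being locked is an open condition among even functions for the norm $\|\cdot\|_\theta$. This gives openness in both parts.

For density, let $u\in C^{0,\alpha}(M)$ and $\eps\in(0,1)$, and put $f=F+u$. Take $\cO$ and $u_0$ from Proposition \ref{P:main}, and let
\[
u_1=u_0+\eps\,d_M(\cdot,\pi\cO).
\]
By Lemma \ref{L:lock}, $f+u_1$ is locked on $\cO$. Moreover $\|u_1\|_\alpha\le C\eps$, where here and below $C$ depends only on $M$ and $\alpha$.

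Mollifying in finitely many charts gives functions $g_n\in C^\infty(M)$ with $\|g_n\|_\alpha\le C\eps$ and $\|g_n-u_1\|_0\to0$. The interpolation inequality $[g]_\theta^2\le2\|g\|_0[g]_\alpha$ shows that $\|g_n-u_1\|_\theta\to0$. Hence $F+u+g_n$ is locked on $\cO$ for large $n$. This proves Part I).

If $\alpha=1$ and $u\in C^1(M)$, then $u+g_n\in C^1(M)$. The $C^1$ norm of $g_n$ is at most $C\eps$, since it is controlled by $\|g_n\|_1$. This proves Part II). In both parts the added function $g_n$ is smooth. \qed

\section{Proofs of technical lemmas}\label{S:tech}

\subsection{Proof of Lemma \ref{L:chain}}
We use two standard properties of smooth Anosov flows; see \cite{FH} or \cite[Section 3]{HLMXZ2}. There are $C,\lambda>0$ such that the following hold for all small $\delta$.
\begin{itemize}
\item[(a)] If $d(v,v')\le\delta$, there are $v''\in SM$ and $|\tau|\le C\delta$ such that, for all $t\ge0$,
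\[
d(\phi_{-t}v'',\phi_{-t}v)\le C\delta e^{-\lambda t},\qquad
d(\phi_tv'',\phi_{t+\tau}v')\le C\delta e^{-\lambda t}.
\]
\item[(b)] If $\ell\ge1/2$ and $d(v,\phi_\ell v)\le\delta$, there are $v'$ and $\ell'$ with $\phi_{\ell'}v'=v'$, $|\ell'-\ell|\le C\delta$ and
\[
d(\phi_tv,\phi_tv')\le C\delta e^{-\lambda\min\{t,\ell-t\}}\qquad(0\le t\le\ell).
\]
\end{itemize}
Property (b) is usually stated for large $\ell$. For $\ell$ in a compact subinterval of $[1/2,\infty)$ it follows from compactness and the nondegeneracy of closed orbits.

Some segment of the chain has length at least $1/4$. Use (a) to replace it and its successor by one segment through $v''$. This changes the length and the two outer endpoints by $O(\delta)$. It changes the integral of $f$ by $O(\|f\|_\alpha\delta^\alpha)$, because $e^{-\alpha\lambda t}$ is integrable. Repeat the operation with the new segment and its successor. After at most three steps we have one segment, of length at least $1/2$, whose endpoints are $O(\delta)$ apart. Property (b) closes it with errors of the same orders. Finally, decrease $\delta_0$ so that $C_0\delta_0\le1/20$. \qed

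\subsection{Two geodesic arcs}

\begin{lem}\label{L:arcs}
There is $C_1\ge1$, depending only on $M$, with the following property. If $A$ is a segment of length at most $1$, $v\notin\widehat A$ and $\zeta>0$, then the set
\[
\{t\in[0,1]:\ d_M(\pi\phi_tv,\pi A)<\zeta\}
\]
has diameter at most $C_1\zeta/d(v,\widehat A)$.
\end{lem}

\begin{proof}
Let $t_0<t_1$ belong to the set and put $\tau=t_1-t_0$. If $\tau\le4\zeta$, the required bound on $\tau$ holds as soon as $C_1\ge4\operatorname{diam}SM$. So assume $\tau>4\zeta$.

Let $p_i=\pi\phi_{t_i}v$ and choose $q_i\in\pi A$ with $d_M(p_i,q_i)<\zeta$. Then $\tau'=d_M(q_0,q_1)$ satisfies $|\tau'-\tau|\le2\zeta$. Both geodesic arcs are shorter than the injectivity radius, so
\[
\exp_{p_0}^{-1}p_1=\tau\,\phi_{t_0}v,\qquad\exp_{q_0}^{-1}q_1=\tau'x\quad\text{for some }x\in A\cup\iota A .
\]
The map $(p,q)\mapsto\exp_p^{-1}q\in TM$ is Lipschitz on the compact set $\{d_M(p,q)\le2\}$. Hence these two vectors are $O(\zeta)$ apart. Normalizing them gives $d(\phi_{t_0}v,x)=O(\zeta/\tau)$. By \eqref{E:basic},
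\[
d(v,\widehat A)\le d(v,\phi_{-t_0}x)=O(\zeta/\tau),
\]
which is the required bound on $\tau$.
\end{proof}

\subsection{Proof of Lemma \ref{L:proj}}
Cut $Y$ into arcs $A_1,\dots,A_n$ with disjoint interiors and lengths in $[1/2,1]$. Put $r_j=d(v,\widehat{A_j})$, and number the arcs so that $r_1\le r_2\le\cdots$. Then $r_1=d(v,\widehat Y)$, and we may assume $r_1>0$.

Fix $r>0$. For each $j$ with $r_j\le r$, there is a time $s_j$, within distance $1$ of the time interval of $A_j$, such that $z_{s_j}$ lies in the closed ball of radius $r$ about $v$ or about $\iota v$. For each of the two balls, choose a maximal $1$-separated subset of the corresponding times $s_j$. By sparsity, each subset has at most $\max\{1,\sqrt{r/G}\}$ elements. The time interval of every arc under consideration comes within distance $2$ of a chosen time, and an interval of length $4$ meets at most $10$ of these time intervals. Therefore
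\[
\#\{j:\ r_j\le r\}\le20\max\{1,\sqrt{r/G}\}.
\]
It follows that $r_j\ge G(j/20)^2$ for $j>20$, and so
\[
\sum_j\frac1{r_j}\le\frac{20}{r_1}+\frac{400}G\sum_{j>20}\frac1{j^2}\le\frac{40}{\min\{r_1,G\}} .
\]
Put $\zeta=\min\{r_1,G\}/(80C_1)$. By Lemma \ref{L:arcs}, the set of $t\in[0,1]$ with $d_M(\pi\phi_tv,\pi Y)<\zeta$ has measure at most $C_1\zeta\sum_jr_j^{-1}\le1/2$. The integral in Lemma \ref{L:proj} is thus at least $\zeta^\alpha/2$, and we may take $c_1=1/(160C_1)$. \qed

\section{Further discussions on damped waves}\label{S:further}

Let $M$ have negative curvature and let $u\in C^\infty(M)$ be positive. The eigenfrequencies of the damped wave equation are the numbers $\tau\in\mathbb C$ for which $(-\Delta-\tau^2-2i\tau u)y=0$ has a nonzero solution. Put
\[
\Sigma(u)=\limsup_{|\operatorname{Re}\tau|\to\infty}\operatorname{Im}\tau .
\]
One always has $\Sigma(u)\le-\beta(u)$ \cite{Le,Sj}. Whether this bound is attained is one of the questions discussed in \cite[Section 2]{No}.

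Let $\varphi^+$ be the infinitesimal unstable Jacobian of the flow and let $\Pr$ denote topological pressure. Schenck \cite{Sc1} proved that
\begin{equation}\label{E:Schenck}
\Sigma(u)\le\Pr(-u-\tfrac12\varphi^+)\qquad\text{whenever the right side is negative.}
\end{equation}
He used the limit of strong damping in \cite{Sc2}, under a thinness hypothesis on the set of least damped trajectories. Theorem \ref{T:main} shows that this set is generically as thin as it can be.

\begin{cor}
Among the positive functions in $C^\infty(M)$, those that are locked on a closed orbit form an open and dense set in the $C^1$ topology. Let $u$ be locked on $\cO$, and let $\chi>0$ be the sum of the positive Lyapunov exponents of $\cO$. Then
\[
\beta(u)=\frac{\la\cO,u\ra}{|\cO|},\qquad
\limsup_{s\to\infty}\big(\Sigma(su)+\beta(su)\big)\le-\frac\chi2 .
\]
In particular, $\Sigma(su)<-\beta(su)$ for all large $s$.
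\end{cor}

\begin{proof}
The first assertion is Part II) of Theorem \ref{T:main} with smooth perturbations. The formula for $\beta(u)$ holds by the definition of locking. By the variational principle,
\[
\Pr(-su-\tfrac12\varphi^+)+s\beta(u)=\max_{\mu\in\cM}\Big\{h(\mu)-\tfrac12\int\varphi^+d\mu-s\Big(\int u\,d\mu-\beta(u)\Big)\Big\}.
\]
The entropy $h$ is upper semicontinuous. So, as $s\to\infty$, the right side decreases to the maximum of $h(\mu)-\frac12\int\varphi^+d\mu$ over the minimizing measures of $u$. These measures have zero entropy. Since the flow preserves volume, $\varphi^+$ has mean $\chi$ on both $\cO$ and $\iota\cO$. The limit is therefore $-\chi/2$. In particular the pressure is negative for large $s$, and \eqref{E:Schenck} applies to $su$.
\end{proof}

Two questions are not settled here. The first is density in $C^r(M)$ for $r>1$: our perturbations are smooth, but they are small only in the norms of Theorem \ref{T:main}. The second is whether Theorem \ref{T:main} holds when $F$ is not even. We used evenness to construct the poles and to reverse pieces in the proof of the Claim.

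\end{document}
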